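\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SSS}{\mathfrak{S}_3}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\sn}{sn}

\title[Surfaces with many real nodes]{Surfaces with many real nodes related to Zolotarev's rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every even degree $d$ we construct a real surface in $\PP^3$ whose only
singularities are $\frac{27}{64}d^3-O(d^2)$ nodes, all of them real.
The best leading coefficient known for real nodes was $\frac5{12}$, obtained
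by Breske, Labs and van Straten from Chmutov's surfaces.

The surfaces come from one symmetric K3 surface in $(\PP^1)^3$, which we pull
back by Zolotarev's rational functions and divide by the symmetric group.
We give their equations, determine all their singular points, and
describe a family of even sets of nodes on them.
\end{abstract}

\maketitle

\section*{Introduction}

How many nodes can a surface of degree $d$ in $\PP^3$ have? This question lies
behind the theory of even sets of nodes (\cite{Bea}, \cite{CaCa}), and through
it behind the rank 6 vector bundles studied by Catanese and Tonoli
(\cite{CaTo1}, \cite{CaTo2}). Call a surface \emph{nodal} if all its complex
singular points are nodes, and let $\mu(d)$ be the largest number of nodes of a
nodal surface of degree $d$. The number $\mu(d)$ is known only for $d\le 6$; see
\cite{Cat} for a recent account. For $d\geq 4$ Miyaoka \cite{Miy} proved that
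$$\mu(d)\le \tfrac49\, d(d-1)^2,$$
and Chmutov \cite{Chm} constructed surfaces with $\frac5{12}d^3-O(d^2)$ nodes.

The real form of the question asks for the largest number $\mu_\RR(d)$ of nodes
of a nodal surface which is defined over $\RR$ and has only real nodes. Many of
the famous examples are of this kind: Kummer's quartic, Barth's sextic and decic,
Labs' septic, Endra\ss' octic and Sarti's dodecic can all be realized with real
nodes only. Breske, Labs and van Straten \cite{BLS} found a real version of
Chmutov's surfaces, which gives
$$\mu_\RR(d)\ge \tfrac5{12}\,d^3-O(d^2).$$
They also showed that $\frac5{12}$ cannot be exceeded by surfaces
$p(x,y)+q(z)=0$ in which $p$ defines a simple arrangement of real lines.
Escudero \cite{Esc} later gained $\lfloor\frac{d-1}2\rfloor$ nodes when $3$
divides $d$. To our knowledge the leading coefficient has not been improved.
The same coefficient $\frac5{12}$ appears in the classical upper bound for the
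number of connected components of a smooth real surface (cf.\ \cite{Bih}), and
hence for the number of solitary real nodes.

The purpose of this paper is to show that $\frac5{12}$ is not the true constant
for real nodes.

\medskip
\noindent{\bf Main Theorem.} {\em For every even $d\ge2$ there is a surface
$F_d\subset\PP^3$ of degree $d$, defined over $\RR$, whose singular locus over
$\CC$ consists of exactly
$$
N(d)=\begin{cases}
\frac1{64}\,(27d^3-70d^2+72d) & \text{if } d\equiv0 \pmod 4,\\[2pt]
\frac1{64}\,(27d^3-70d^2+84d-40) & \text{if } d\equiv2 \pmod 4
\end{cases}
$$
nodes, all of which are real. In particular}
$$\limsup_{d\to\infty}\frac{\mu_\RR(d)}{d^3}\ \ge\ \frac{27}{64}\ >\ \frac5{12}.$$

\medskip
The gain is visible in small degrees. In degree $14$ we get $961$ real nodes, against
$949$ in \cite{BLS}, and the bounds of \cite{BLS} and \cite{Esc} are
improved for every even $d\geq 14$.

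The construction has three ingredients. The first one is the description of
$\PP^3$ as the symmetric cube of $\PP^1$. A rational function $\varphi$ of degree
$n$ transforms a symmetric surface $S\subset(\PP^1)^3$ of type $(k,k,k)$ into a
surface of degree $kn$ in $\PP^3$. Its nodes come from the nodes of $S$ and from
the contact of $S$ with the planes, lines and points determined by the critical
values of $\varphi$. This is explained in section 1.

The second ingredient, in section 2, is what makes the nodes real. We take for
$\varphi$ a Zolotarev function. It has four critical values, which can be
prescribed on the real line and which bound two arcs, and \emph{all} the
preimages of these two arcs are real.

The third ingredient, in section 3, is the surface
$$(xy+yz+zx+c)^2=\kappa\,(1-x^2)(1-y^2)(1-z^2),$$
for two particular numbers $c,\kappa$ in the cubic field defined by
$\lambda^3=4\lambda+4$. It has many contact points, and all their coordinates fall
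inside the two arcs. In section 4 we put the ingredients together.

Several ideas are borrowed. Creating nodes by a covering branched along tangent
planes is due to B.~Segre (\cite{Seg}, see also \cite{CaCe}), and so is the use of
equations of the form ``a square equals a product of linear forms''. The use of
functions with few critical values is Chmutov's. Symmetric products of rational
maps, in particular of those coming from elliptic curves, are standard in complex
dynamics (cf.\ \cite{GHK}), and Zolotarev's functions are classical
(cf.\ \cite{Akh}, \cite{Bog}). Our contribution is their combination into a method for
producing real nodes, and the surface of section 3.

We do not determine the asymptotic behaviour of $\mu_\RR(d)$: a gap remains
between $\frac{27}{64}=0.4218\ldots$ and $\frac49=0.4444\ldots$. We obtain nothing new in
odd degree, and we do not decide whether $\mu_\RR(d)=\mu(d)$.

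\section{Symmetric surfaces, contact points, and nodal surfaces in $\PP^3$}

In this section we work over $\CC$. We identify $\PP^3$ with the space of binary
cubic forms, and we let
$$\pi:\ (\PP^1)^3\ra\PP^3$$
be the map sending a triple to the cubic with these roots. It is the quotient
by the symmetric group $\SSS$, and it is defined over $\RR$. Its Jacobian
determinant is a Vandermonde determinant, so $d\pi$ is invertible exactly at
the triples with three distinct entries.

A surface in $(\PP^1)^3$ will be called {\bf symmetric of degree $m$} if it is
defined by an $\SSS$-invariant form of tridegree $(m,m,m)$. By the fundamental theorem on
symmetric functions, such a form is the pull-back of a unique form of degree $m$ on
$\PP^3$. The latter is real if the former is real.

\begin{lem}\label{descent}
Let $X\subset(\PP^1)^3$ be a symmetric surface of degree $m$ whose singular points
are all nodes, and let $F\subset\PP^3$ be the surface of degree $m$ with
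$\pi^*F=X$. Then $F$ is nodal, and its nodes are the images of those nodes of $X$
which have three distinct coordinates.
\end{lem}

\begin{proof}
Let $f$ be a local equation of $F$ at a singular point $\pi(q)$. Then $f\circ\pi$
has no linear part at $q$, and its quadratic part is the quadratic part of $f$
composed with $d\pi_q$. So $q$ is a singular point of $X$, hence a node, and this forces
$d\pi_q$ to be invertible. Thus $q$ has distinct coordinates. At such points $\pi$ is a
local isomorphism, which gives both assertions.
\end{proof}

We now fix a finite set $C\subset\PP^1$ and a surface $S\subset(\PP^1)^3$. We write
$\Phi$ for a local equation of $S$, and $x_1,x_2,x_3$ for local coordinates on the
three factors.

\begin{defn}
Let $J\subset\{1,2,3\}$. A point $p=(p_1,p_2,p_3)$ of $S$ is a {\bf contact point
of type $J$} if
$$p_j\in C\ \text{ for } j\in J,\qquad
\frac{\partial\Phi}{\partial x_i}(p)=0\ \text{ for } i\notin J.$$
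\end{defn}

It is convenient to picture a grid. Fixing one, two or three coordinates at values
in $C$ gives a {\bf face}, an {\bf edge} or a {\bf vertex}. The contact points with
$|J|=0,1,2,3$ are respectively the singular points of $S$, the singular points of
its sections by the faces, its multiple intersections with the edges, and the
vertices lying on $S$.

\medskip
\noindent{\bf MAIN ASSUMPTION:} {\em for every contact point $p$ of type $J$,
\begin{enumerate}
\item $p_i\notin C$ for all $i\notin J$;
\item the Hessian of $\Phi$ at $p$ with respect to the variables $x_i$,
$i\notin J$, is nondegenerate.
\end{enumerate}}
\medskip

Both conditions are empty for a vertex. By (1) the type of a contact point $p$ is
determined by $p$, and we denote it by $J(p)$. By (2) there are only finitely many
contact points. Moreover
\begin{equation}\label{transv}
\frac{\partial\Phi}{\partial x_j}(p)\neq0\quad\text{for } j\in J(p).
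\end{equation}
Indeed, otherwise $p$ would also be a contact point of type $J(p)\setminus\{j\}$, and
$p_j\in C$ would contradict (1).

\begin{prop}\label{pullback}
Let $S$ satisfy the main assumption. Let $\varphi:\PP^1\ra\PP^1$ be a nonconstant rational
function whose critical points are simple and whose critical values lie in $C$, and
set $X:=(\varphi\times\varphi\times\varphi)^*S$.

Then a point $q$ is singular on $X$ if and only if
$p=(\varphi(q_1),\varphi(q_2),\varphi(q_3))$ is a contact point and $q_j$ is a
critical point of $\varphi$ for every $j\in J(p)$. All these singular points are nodes.
\end{prop}

\begin{proof}
Let $q\in X$, and let $J$ be the set of indices $j$ for which $q_j$ is critical.
Then $p_j\in C$ for $j\in J$. Choose local coordinates centred at $q$ and at $p$ in
which the map is
$$x_j=t_j^2\quad(j\in J),\qquad x_i=t_i\quad(i\notin J).$$
Denoting by subscripts the derivatives of $\Phi$ at $p$, the equation of $X$ is
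$$\sum_{i\notin J}\Phi_i\,t_i+\sum_{j\in J}\Phi_j\,t_j^2
+\frac12\sum_{i,l\notin J}\Phi_{il}\,t_it_l+(\text{terms of order}\ge3).$$
Hence $q$ is singular exactly when $p$ is a contact point of type $J$. In this case
the quadratic part is nondegenerate, by (\ref{transv}) and by condition (2).

Finally, suppose that $p$ is a contact point and that $q_j$ is critical for all
$j\in J(p)$. By condition (1) no other $q_i$ is critical. So $J=J(p)$, and $q$ is
singular.
\end{proof}

\section{Zolotarev's functions and real nodes}

We fix two real numbers $0<b<a$, and we set
$$C:=\{\pm a,\pm b\},\qquad
I:=[-b,b]\ \cup\ \{x\in\RR : |x|\ge a\}\cup\{\infty\}.$$
Thus $I$ is the union of two disjoint arcs of $\PP^1(\RR)$, with end points in
$C$. The following facts are classical. We include the proof since we need the
exact numbers.

\begin{prop}\label{zolo}
For every $n\ge1$ there is a real rational function $\varphi_n$ of degree $n$ such
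that:
\begin{enumerate}
\item $\varphi_n^{-1}(I)\subset\PP^1(\RR)$;
\item the critical points of $\varphi_n$ are simple, and its critical values lie in $C$;
\item there are $r:=\lfloor\frac{n-1}2\rfloor$ critical points over each of $a$ and $b$, and
$r':=\lfloor\frac n2\rfloor$ critical points over each of $-a$ and $-b$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\sn$ be Jacobi's function of modulus $b/a$, with quarter periods $K$ and $iK'$,
and put $\xi(u):=b\,\sn(u+K)$. This is an even elliptic function of order two for the
lattice $\Lambda:=4K\ZZ+2iK'\ZZ$, and it is real on $\RR$. From the standard properties of
$\sn$ (cf.\ \cite{Akh}) we have, for $j\in\ZZ$,
$$\xi(2Kj)=(-1)^jb,\qquad \xi(2Kj+iK')=(-1)^ja,$$
and $\xi$ maps the lines $\RR$ and $\RR+iK'$ onto the two arcs of $I$. Since
$\xi(u)=\xi(u')$ if and only if $u'\equiv\pm u$ modulo $\Lambda$, it follows that
$\xi^{-1}(I)=\RR+iK'\ZZ$.

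Let $\wp_n$ be the Weierstrass function of the sublattice
$$\Lambda_n:=4nK\ZZ+2iK'\ZZ.$$
The function $\xi$ is even and $\Lambda_n$-periodic, of order $2n$ for this lattice.
Therefore $\xi=\varphi_n\circ\wp_n$ for a rational function $\varphi_n$ of degree
$n$. It is real, because $\xi$ and $\wp_n$ both commute with complex conjugation.

If $\xi(u)\in I$, then $u\in\RR+iK'\ZZ$, so $\bar u\equiv u$ modulo $\Lambda_n$.
Hence $\wp_n(u)\in\PP^1(\RR)$. As $\wp_n$ is surjective, this proves (1).

The local degree of $\xi$ is $2$ on $\frac12\Lambda$ and $1$ elsewhere, and the local
degree of $\wp_n$ is $2$ on $\frac12\Lambda_n$ and $1$ elsewhere. So the critical points of
$\varphi_n$ are simple, and they are the images under $\wp_n$ of the points of
$\frac12\Lambda\setminus\frac12\Lambda_n$. Up to sign and modulo $\Lambda_n$, these
points are $2Kj$ and $2Kj+iK'$ with $0<j<n$. There are $r$ even and $r'$ odd values
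of $j$, whence (2) and (3).
\end{proof}

\begin{rem}
It matters that only the real period is multiplied by $n$. Multiplication by $m$
on the elliptic curve also gives a function with critical values in $C$, but it has
degree $m^2$ and only $O(m)$ real critical points.
\end{rem}

\begin{defn}
If $S$ satisfies the main assumption, its {\bf weight} is
$$w(S):=\sum_p 2^{\,3-|J(p)|},$$
the sum being taken over all contact points $p$.
\end{defn}

\begin{thm}\label{transfer}
Let $S\subset(\PP^1)^3$ be a real symmetric surface of degree $k$. Suppose that $S$
satisfies the main assumption for $C=\{\pm a,\pm b\}$, and that every contact point
lies in $I\times I\times I$. Let $F\subset\PP^3$ be defined by
$$\pi^*F=(\varphi_n\times\varphi_n\times\varphi_n)^*S.$$
Then $F$ is a real nodal surface of degree $d=kn$, and all its nodes are real.

The nodes are the sets $\{q_1,q_2,q_3\}$ of three distinct points such that
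$p=(\varphi_n(q_1),\varphi_n(q_2),\varphi_n(q_3))$ is a contact point and $q_j$ is
critical for $j\in J(p)$. Their number is
$$\frac{w(S)}{48\,k^3}\,d^3+O(d^2).$$
\end{thm}

\begin{proof}
The pull-back of $S$ is a real symmetric surface of degree $kn$. Proposition
\ref{pullback} and lemma \ref{descent} show that $F$ is nodal, with the stated
nodes. By proposition \ref{zolo} (1) the three points $q_i$ are real, so the
cubic with these roots is a real point of $\PP^3$.

A contact point $p$ gives $n$ choices for each $q_i$ with $i\notin J(p)$, and
$\frac n2+O(1)$ choices for each $q_j$ with $j\in J(p)$. Only $O(n^2)$ of the
resulting triples have two equal entries. Summing over $p$ and dividing by
$|\SSS|=6$ we get $\frac1{48}w(S)n^3+O(n^2)$ nodes.
\end{proof}

For $k=2$ the constant $\frac5{12}$ corresponds to the weight $160$, so we need a
surface of larger weight.

\section{A symmetric K3 surface of weight 162}

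Let $\lambda$ be the unique real root of
\begin{equation}\label{cubic}
\lambda^3=4\lambda+4 .
\end{equation}
One has $2.3829<\lambda<2.3830$. We define
\begin{gather*}
a:=\sqrt{\frac{\lambda+1}{\lambda+2}},\qquad b:=\frac1{\sqrt{\lambda+2}},\\
c:=\lambda-1-\frac1\lambda,\qquad \kappa:=\lambda(\lambda-2),\qquad h:=\frac{1+c}2 .
\end{gather*}
Up to an error less than $10^{-3}$,
$$a\approx0.879,\quad b\approx0.478,\quad c\approx0.963,\quad
\kappa\approx0.913,\quad h\approx0.982 .$$
Numerical values will be used only to check strict inequalities. The inequalities needed
for the position of the contact points are
\begin{equation}\label{order}
0<\frac{b^2}a<b<a<h<1<\frac{a^2}b .
\end{equation}

\begin{lem}\label{ident}
The following identities hold:
\begin{gather}
a^2+b^2=1,\qquad 1-\kappa=\lambda(1-c),\qquad \lambda(1+c)=\lambda^2-1,\label{id1}\\
ab=\frac1\lambda,\qquad \kappa=4b^2,\label{id2}\\
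c-a^2=2ab^3,\qquad c+b^2-2ab=2a^2b^2.\label{id3}
\end{gather}
\end{lem}

\begin{proof}
The identities (\ref{id1}) are immediate from the definitions. Equation
(\ref{cubic}) can be written as $\lambda^2(\lambda+1)=(\lambda+2)^2$ and as
$\lambda(\lambda-2)(\lambda+2)=4$, which gives (\ref{id2}). Next,
$$\lambda(\lambda+2)\,c=\lambda^3+\lambda^2-3\lambda-2=\lambda(\lambda+1)+2,$$
so that $c=a^2+2b^2/\lambda=a^2+2ab^3$. It follows that
$$c+b^2-2ab=1-2a^3b=1-\frac{2a^2}\lambda .$$
Finally (\ref{cubic}) gives $(\lambda^2-2)(\lambda+2)=2\lambda(\lambda+1)$, that is,
$\lambda^2-2=2\lambda a^2$. Hence $1-2a^2/\lambda=2/\lambda^2=2a^2b^2$.
\end{proof}

\begin{defn}\label{seed}
Set $A:=xy+yz+zx+c$, regarded as a form of tridegree $(1,1,1)$. We let
$S\subset(\PP^1)^3$ be the real symmetric surface of degree $2$ with equation
$$\Phi:=A^2-\kappa\,(1-x^2)(1-y^2)(1-z^2)=0 .$$
\end{defn}

The surface $S$ is also invariant under $(x,y,z)\mapsto(-x,-y,-z)$. We study it by
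projecting to the first two factors. All the polynomials below are to be read as
multihomogeneous forms, so that points at infinity are included.

\begin{lem}\label{double}
The projection $S\ra\PP^1\times\PP^1$ is a finite double cover, with branch curve
$$(1-x^2)(1-y^2)\,\Gamma(x,y)=0,$$
where $\Gamma$ is the form of bidegree $(2,2)$
$$\Gamma:=2xy+1+c-\lambda(1-x^2)(1-y^2).$$
The curve $\Gamma=0$ is smooth. For $v\in C=\{\pm a,\pm b\}$ one has
\begin{equation}\label{square}
\Gamma(v,y)=\lambda(1-v^2)\,(y-y_v)^2,\qquad
y_{\pm a}=\mp\frac{a^2}b,\quad y_{\pm b}=\mp\frac{b^2}a .
\end{equation}
\end{lem}

\begin{proof}
Put $L:=x+y$, $M:=xy+c$ and $R:=\kappa(1-x^2)(1-y^2)$. Then $A=Lz+M$ and
$$\Phi=(L^2+R)z^2+2LMz+(M^2-R).$$
If the three coefficients vanish, then $L=M=R=0$. But $L=R=0$ implies
$(x,y)=\pm(1,-1)$, and there $M=c-1\ne0$. So the projection is finite.

One quarter of the discriminant of $\Phi$ in $z$ is $R\,(R+L^2-M^2)$. From
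$(x+y)^2=(1+xy)^2-(1-x^2)(1-y^2)$ and from (\ref{id1}) we get
$$R+L^2-M^2=(1-c)(2xy+1+c)-(1-\kappa)(1-x^2)(1-y^2)=(1-c)\,\Gamma .$$
This gives the branch curve.

Write now $U:=1-x^2$, so that $\Gamma=\lambda Uy^2+2xy+(1+c-\lambda U)$. By
(\ref{id1}) and (\ref{id2}), one quarter of its discriminant in $y$ is
\begin{align*}
x^2-\lambda U(1+c-\lambda U)&=1-\lambda^2U+\lambda^2U^2\\
&=1-\lambda^2x^2(1-x^2)=\lambda^2(x^2-a^2)(x^2-b^2).
\end{align*}
This binary quartic has four simple roots, hence $\Gamma=0$ is smooth. For $x=v\in C$
the double root is $y_v=-v/(\lambda(1-v^2))$. Using $1/\lambda=ab$ and $a^2+b^2=1$
we obtain (\ref{square}).
\end{proof}

\begin{prop}\label{contact}
The surface $S$ satisfies the main assumption for $C=\{\pm a,\pm b\}$. Up to
permutation of the coordinates, its contact points are the following.
\begin{enumerate}
\item Twelve nodes: $(1,-1,\infty)$, $(1,1,-h)$ and $(-1,-1,h)$.
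\item Twelve points on the faces: $(v,y_v,y_v)$ for $v\in C$.
\item Eighteen vertices: $(a,-a,b)$, $(a,-a,-b)$, $(b,b,-a)$ and $(-b,-b,a)$.
\end{enumerate}
All of them lie in $I\times I\times I$, and $w(S)=162$.
\end{prop}

\begin{proof}
By lemma \ref{double}, locally over $\PP^1\times\PP^1$ the surface $S$ has an equation
\begin{equation}\label{local}
\zeta^2=(\text{unit})\cdot(1-x^2)(1-y^2)\,\Gamma(x,y).
\end{equation}
We go through the four kinds of contact points. By symmetry it is enough to consider the
faces $x=v$ and the edges $x=v$, $y=v'$.

\smallskip
{\em Singular points.} The branch curve consists of the smooth curve $\Gamma=0$ and
of the four lines $x=\pm1$, $y=\pm1$, which meet each other in the four points
$(\pm1,\pm1)$. The curve $\Gamma=0$ meets the line $x=\pm1$ in the two distinct points
$y=\mp h$ and $y=\infty$, hence transversally. The same holds with $x$ and $y$
exchanged. Since $h\neq\pm1$, the branch curve has exactly $4+8=12$ singular points,
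all of them ordinary double points. So $S$ has exactly twelve singular points, and they
are nodes.

At each of the twelve points listed in (1), the form $A$ and two of the three
factors $1-x^2$, $1-y^2$, $1-z^2$ vanish. These are therefore the twelve nodes.
By (\ref{order}) their coordinates lie in $I\setminus C$.

\smallskip
{\em Faces.} Let $v\in C$. By (\ref{local}) and (\ref{square}), the curve
$S\cap\{x=v\}$ is the double cover of the $y$-line with branch divisor
$(1-y^2)(y-y_v)^2=0$, and $y_v\ne\pm1$ by (\ref{order}). So this curve has exactly
one singular point, which is an ordinary double point lying over $y=y_v$. Being unique, it is
fixed by the exchange of $y$ and $z$. Hence it is $(v,y_v,y_v)$. By (\ref{order}) we have
$y_v\in I\setminus C$.

\smallskip
{\em Edges.} Let $v,v'\in C$. Since $v'\neq y_v$ and $v,v'\ne\pm1$, the point $(v,v')$
is not on the branch curve. So the edge $x=v$, $y=v'$ meets $S$ in two distinct
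points, and there is no contact point with $|J|=2$.

The main assumption is now verified, as it imposes no condition on the vertices.

\smallskip
{\em Vertices.} We have $\kappa=4b^2$, $1-a^2=b^2$ and $1-b^2=a^2$. So a vertex
having $m$ coordinates equal to $\pm b$ lies on $S$ if and only if
$$|A|=2a^mb^{4-m}.$$
Up to permutations and the global change of sign there are ten vertices. They are listed
below, with values correct to within $10^{-2}$.
$$
\begin{array}{l|c|c||l|c|c}
\text{vertex}&A&2a^mb^{4-m}&\text{vertex}&A&2a^mb^{4-m}\\ \hline
(a,a,a)&3.28&0.10&(b,b,a)&2.03&0.35\\
(a,a,-a)&0.19&0.10&(b,-b,a)&0.74&0.35\\
(a,a,b)&2.57&0.19&(b,b,-a)&c+b^2-2ab&2a^2b^2\\
(a,a,-b)&0.90&0.19&(b,b,b)&1.65&0.65\\
(a,-a,b)&c-a^2&2ab^3&(b,b,-b)&0.74&0.65
\end{array}
$$
By (\ref{id3}) the vertices $(a,-a,b)$ and $(b,b,-a)$ lie on $S$, while the other
eight do not. The orbits of these two have $12$ and $6$ elements, which gives (3).

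Finally $w(S)=8\cdot12+4\cdot12+18=162$.
\end{proof}

\begin{rem}
The numbers $c,\kappa$ may be explained as follows. For general $c$ and $\kappa$ the
surface of definition \ref{seed} has twelve nodes, and four further sections
$x=\text{const}$ with a double point. Taking these four values as $C$ gives the weight $144$,
that is, the constant $\frac38$. Asking that $S$ contain the two orbits of vertices
imposes two conditions on the two parameters, and our choice is a solution. What is
special about this solution is that it is real and satisfies (\ref{order}).
\end{rem}

\section{The surfaces $F_d$ and their even sets of nodes}

In this section we prove the main theorem, we compare it with the earlier
bounds, and we exhibit some even sets of nodes on the new surfaces.

Let $d=2n$. Write $\varphi_n=P/Q$, where $P,Q$ are coprime real binary forms of degree $n$
and $\varphi_n$ is the function of proposition \ref{zolo} for the numbers $a,b$ of
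section 3. For a cubic with roots $t_1,t_2,t_3$ put $P_i:=P(t_i)$ and
$Q_i:=Q(t_i)$. The symmetric expression
$$A_n:=P_1P_2Q_3+P_1Q_2P_3+Q_1P_2P_3+c\,Q_1Q_2Q_3$$
is a real form of degree $n$ on $\PP^3$. We define
\begin{equation}\label{Fd}
F_d:=\Big\{A_n^2=\kappa\prod_{i=1}^3\,(Q_i^2-P_i^2)\Big\}\subset\PP^3 .
\end{equation}

\medskip
\noindent{\bf Main Theorem.} {\em For every even $d\ge2$ the surface $F_d$ is real,
of degree $d$, and its singular locus over $\CC$ consists of exactly
$$
N(d)=\begin{cases}
\frac1{64}\,(27d^3-70d^2+72d) & \text{if } d\equiv0 \pmod 4,\\[2pt]
\frac1{64}\,(27d^3-70d^2+84d-40) & \text{if } d\equiv2 \pmod 4
\end{cases}
$$
nodes, all of which are real. In particular
$\limsup\mu_\RR(d)/d^3\ge\frac{27}{64}$.}

\begin{proof}
By construction $\pi^*F_d$ is the pull-back of $S$ by
$\varphi_n\times\varphi_n\times\varphi_n$. By proposition \ref{contact} we can apply theorem
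\ref{transfer}. Hence $F_d$ is nodal and all its nodes are real. It remains to count them.

Each of the values $\pm1,\ \infty,\ \pm h,\ y_v$ lies outside $C$, so it has $n$ distinct
preimages. Recall also that $r+r'=n-1$. The sets of three distinct points described
in theorem \ref{transfer} are then distributed as follows.
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{l|l}
\text{contact points}&\text{number of nodes of }F_d\\ \hline
(1,-1,\infty)&n^3\\
(1,1,-h),\ (-1,-1,h)&2n\binom n2=n^2(n-1)\\
(v,y_v,y_v),\ v\in C&(2r+2r')\binom n2=n(n-1)^2\\
(a,-a,b),\ (a,-a,-b)&rr'(r+r')=rr'(n-1)\\
(b,b,-a),\ (-b,-b,a)&\binom r2r'+\binom{r'}2r=\frac12rr'(n-3)
\end{array}
$$
The total is
$$3n^3-3n^2+n+\tfrac12\,rr'\,(3n-5).$$
Here $rr'=\frac14n(n-2)$ for $n$ even, and $rr'=\frac14(n-1)^2$ for $n$ odd.
Substituting $n=d/2$ we obtain $N(d)$.
\end{proof}

\begin{cor}
For every even $d\ge10$, the number $N(d)$ is larger than the number of nodes
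of the surfaces of degree $d$ constructed in \cite{BLS} and in \cite{Esc}.
\end{cor}

\begin{proof}
For even $d$ the surfaces of \cite[Theorem 1]{BLS} have
$\frac1{12}(5d^3-13d^2+12d)$ nodes if $3\mid d$, and
$\frac1{12}(5d^3-13d^2+16d-8)$ nodes otherwise. Those of \cite{Esc} have
$\frac d2-1$ more nodes when $3\mid d$. All these numbers are at most
$E(d):=\frac1{12}(5d^3-13d^2+18d-8)$. For $d\ge4$ we have
$N(d)\ge\frac1{64}(27d^3-70d^2+72d)$, hence
$$192\,\big(N(d)-E(d)\big)\ge d^3-2d^2-72d+128 .$$
The right hand side is positive for $d\ge10$.
\end{proof}

In degrees $10$ and $12$ the special surfaces of Barth and Sarti, with $345$ and $600$
real nodes, remain ahead (cf.\ \cite{BLS}). Here are some further values.
$$
\begin{array}{l|cccccc}
d&14&16&18&20&24&30\\ \hline
\text{\cite{BLS}, \cite{Esc}}&949&1450&2105&2926&5171&10319\\
N(d)&961&1466&2129&2960&5229&10445\\
\text{Miyaoka's bound}&1051&1600&2312&3208&5642&11213
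\end{array}
$$

\medskip
We turn to even sets. Let $H$ be the hyperplane class on the minimal resolution of a nodal
surface, and let $E_p$ be the exceptional curve over the node $p$. For $\delta\in\{0,1\}$, a
set $\Delta$ of nodes is called $\delta/2$-even if $\sum_{p\in\Delta}E_p+\delta H$ is
divisible by $2$ in the Picard group. By \cite{CaCa} every such set is the corank 2
locus of a symmetric map of vector bundles on $\PP^3$. For the following sets this map is
just a $2\times2$ matrix of forms.

Let $Z:=\varphi_n^{-1}(\{1,-1\})$, a set of $d$ real points. For $s\in Z$ let $\ell_s$ be a real
linear form defining the plane of the cubics which vanish at $s$. The zeros of
$Q^2-P^2$ are the points of $Z$. Therefore, after rescaling one of the $\ell_s$, equation
(\ref{Fd}) becomes
\begin{equation}\label{tropes}
A_n^2=\prod_{s\in Z}\ell_s .
\end{equation}

\begin{prop}
Let $T$ be a nonempty proper subset of $Z$, and let $\delta\equiv|T|$ modulo $2$. Then $F_d$
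is the determinantal surface of the real symmetric matrix
$$\begin{pmatrix}\prod_{s\in T}\ell_s&A_n\\[2pt] A_n&\prod_{s\notin T}\ell_s\end{pmatrix}.$$
The corank 2 locus $\Delta_T$ of this matrix is a $\delta/2$-even set of
$\frac d2\,|T|\,(d-|T|)$ real nodes.
\end{prop}

\begin{proof}
The first assertion is (\ref{tropes}). By the list in the proof of the main
theorem, a node having one root in $Z$ has exactly two roots in $Z$, and each pair of
distinct points of $Z$ occurs in exactly $n$ nodes. A point of $\Delta_T$ is singular on
$F_d$, and it has one root in $T$ and one in $Z\setminus T$. Conversely, $A_n$ vanishes at every
node with this property, by (\ref{tropes}). So $\Delta_T$ consists of $n\,|T|\,(d-|T|)$ nodes.

No line $\ell_s=\ell_{s'}=0$ lies on $F_d$, since it would be singular.
Hence (\ref{tropes}) shows that the divisor of $\ell_s$ on the smooth locus of $F_d$ is twice a
divisor. On the resolution, $\ell_s$ vanishes to order one along each $E_p$ with
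$\ell_s(p)=0$. Thus $H+\sum_{\ell_s(p)=0}E_p$ is divisible by $2$. When we sum over $s\in T$, the
nodes with two roots in $T$ are counted twice, and those of $\Delta_T$ once.
\end{proof}

\begin{rem}
Theorem \ref{transfer} reduces further progress to a finite problem for each $k$, namely
to find a real symmetric surface of degree $k$, as in that theorem, of weight greater than
$\frac{81}4k^3$. Miyaoka's bound, applied to the resulting surfaces for $n\to\infty$, shows
that $w(S)\le\frac{64}3k^3$. For $k=2$ this leaves only the weights $163,\dots,170$. We do not
know whether any of them occurs with all contact points in $I\times I\times I$.
\end{rem}

\end{document}
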